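# The Kneser–Poulsen inequality up to a factor linear in the dimension, and its entropic forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that contracting the centers of any number of congruent balls in $\mathbb R^d$ increases the volume of their union by a factor of at most $40d$. The classical factor is $3^d$. For arbitrary radii we obtain $O(d\log d)$ for unions and $e\sqrt d$ for intersections. We deduce the entropic Kneser–Poulsen inequality, with error $O(\log d)/(1-\alpha)$, for every order $\alpha\in[0,1)$, every input, every contraction and every radially decreasing noise. For radial log-concave noise the error is $O(\sqrt{d\log d})$ uniformly in $\alpha\in[0,1]$. We also prove the exact entropic inequality in the plane and for several classes of contractions.

## 1. Introduction

Write $B(x,r)$ for the open Euclidean ball. A configuration $y_1,\dots,y_N\in\mathbb R^d$ is a *contraction* of $x_1,\dots,x_N\in\mathbb R^d$ if $|y_i-y_j|\le |x_i-x_j|$ for all $i,j$. The Kneser–Poulsen conjecture says that contracting the centers of a family of balls cannot increase the volume of their union. Its companion says that it cannot decrease the volume of their intersection.

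For a density $f$, the Rényi entropy is $h_\alpha=\frac1{1-\alpha}\log\int f^\alpha$, with $h_0=\log\operatorname{vol}\{f>0\}$, $h_1=-\int f\log f$ and $h_\infty=-\log\|f\|_\infty$. Aishwarya, Alam, Li, Myroshnychenko and Zatarain-Vera [1] asked when
$$h_\alpha(T(X)+W)\le h_\alpha(X+W)\tag{1}$$
holds, where $T:\mathbb R^d\to\mathbb R^d$ is 1-Lipschitz and $W$ is a symmetric noise independent of $X$. For $\alpha=0$ and $W$ uniform on a ball, (1) is the Kneser–Poulsen conjecture for congruent balls.

### Previous results

**Volumes.** Both conjectures hold for continuous contractions (Csikós [10]; see also [7]) and in the plane (Bezdek and Connelly [7]). They also hold for *strong contractions*, which contract each coordinate separately (Bezdek and Naszódi [9]). They are known for $N\le d+3$ [7], for $N\le d+4$ (Wu and Peng [14]) and for $N\le d+5$ (Arman, Bondarenko, Prymak and Radchenko [4]). See [4] for further special cases.

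For arbitrary configurations, Kneser [12] proved the union inequality for congruent balls with an extra factor $3^d$. Vitali's covering lemma gives the same factor for arbitrary radii. I know of no earlier subexponential factor, for unions or for intersections.

**Entropies.** For radially symmetric log-concave $W$ and arbitrary $X$ and $T$, inequality (1) is proved for $\alpha=2$ in [1, Theorem 4.2]. For other orders, [1, Corollary 4.3] gives (1) for log-concave $X$ with the error $d\,\big|\frac{\log\alpha}{\alpha-1}-\log 2\big|$. This error is about $0.307d$ at $\alpha=1$ and diverges as $\alpha\to0$.

The same paper observes that the intersection inequality for $m$ balls gives (1) for ball noise at the integer order $m$. It also treats affine maps, strong contractions and gradients of convex functions, for log-concave $X$ (also unconditional in the last two cases).

For Gaussian $W$, Aishwarya and Li proved (1) for all orders [2], and proved the stronger majorization statement for $d\le2$ [3].

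### New results

Put
$$K_d=440\,d\log_2(8d),\qquad M_d=\frac{e^d\,d!}{d^d}\le e\sqrt d .$$

**Theorem 1.** *Let $(y_i)_{i\le N}$ be a contraction of $(x_i)_{i\le N}$ in $\mathbb R^d$, and let $r_1,\dots,r_N>0$.*

*(a) With $L=\max r_i/\min r_i$,*
$$\operatorname{vol}\bigcup_i B(y_i,r_i)\le 40\,d\,L^2\,\operatorname{vol}\bigcup_i B(x_i,r_i).$$
*In particular, the factor is $40d$ for congruent balls.*

*(b) For arbitrary radii, $\operatorname{vol}\bigcup_i B(y_i,r_i)\le K_d\operatorname{vol}\bigcup_i B(x_i,r_i)$.*

*(c) For arbitrary radii, $\operatorname{vol}\bigcap_i B(x_i,r_i)\le M_d\operatorname{vol}\bigcap_i B(y_i,r_i)$.*

Thus both conjectures hold for $\operatorname{vol}^{1/d}$ up to a factor $1+O(\log d/d)$, with no restriction on the configuration.

Call $W$ *radially decreasing* if its density is a nonincreasing function of $|z|$. Every radially symmetric log-concave vector has this property.

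**Theorem 2.** *Let $X$ be any random vector in $\mathbb R^d$, let $T$ be 1-Lipschitz, and let $W$ be radially decreasing and independent of $X$.*

*(a) For $0\le\alpha<1$,*
$$h_\alpha(T(X)+W)\le h_\alpha(X+W)+\frac{\log K_d}{1-\alpha}.$$
*If $W$ is uniform on a ball, $K_d$ may be replaced by $40d$.*

*(b) If $W$ is also log-concave, then for all $0\le\alpha\le1$, with an absolute constant $C$,*
$$h_\alpha(T(X)+W)\le h_\alpha(X+W)+C\sqrt{d\log(2d)}.$$

*(c) For every integer $m\ge2$,*
$$h_m(T(X)+W)\le h_m(X+W)+\frac{\log M_d}{m-1}.$$

For $\alpha\le 1$ this replaces the linear error of [1] by a sublinear one, which is logarithmic for each fixed $\alpha<1$. It needs no hypothesis on $X$ and includes the geometric endpoint $\alpha=0$.

**Theorem 3.** *Let $X,T,W$ be as in Theorem 2. Suppose that $d\le2$, or that $T$ is affine, or a strong contraction, or the gradient of a convex function. Then the density of $X+W$ is majorized by that of $T(X)+W$. Hence (1) holds exactly for every $\alpha\in[0,\infty]$ for which both sides are defined.*

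This extends the planar theorem of [3] from Gaussian noise to all radially decreasing noise. For radial noise and these classes of maps, it also removes the hypotheses on $X$ in [1].

The exact Kneser–Poulsen conjecture is not proved here. For general $T$ and $d\ge3$, nothing is claimed about non-integer orders $\alpha>1$.

### The idea

The main work is Theorem 1(a). We dualize a Gaussian comparison inequality. For each variance, this gives a partition of space into convex cells in which every index $i$ receives enough Gaussian mass around $x_i$. That mass may lie at the wrong distance from $x_i$, and the right variance depends on $i$.

We therefore run through a grid of variances. For each $i$ we find two consecutive ones between which its mass passes from outside $B(x_i,r_i)$ to inside. Interpolating the two partitions and applying the Brunn–Minkowski inequality converts Gaussian mass into volume inside the ball.

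## 2. Gaussian comparison and intersections

The first lemma is a Slepian-type inequality and is essentially known. Inequality (2) is a limiting case of [2, Theorem 1.5], and for equal weights it is Mourtada's comparison theorem for the Wills functional [13]. Probabilistic comparisons were applied to balls earlier by Gordon and Meyer [11]. The proof below follows the method of [2].

**Lemma 4.** *If $(y_i)$ is a contraction of $(x_i)$, $\lambda>0$ and $b_i\ge0$, then*
$$\int\max_i b_ie^{-\lambda|z-y_i|^2}\,dz\le\int\max_i b_ie^{-\lambda|z-x_i|^2}\,dz,\tag{2}$$
$$\int\min_i b_ie^{-\lambda|z-y_i|^2}\,dz\ge\int\min_i b_ie^{-\lambda|z-x_i|^2}\,dz.\tag{3}$$

*Proof.* By continuity, assume that all $b_i>0$. Consider the motion
$$z_i(t)=(x_i\cos t,\;y_i\sin t)\in\mathbb R^{2d},\qquad 0\le t\le\pi/2.\tag{4}$$
All distances are nonincreasing along it, so $\langle z_i-z_j,\dot z_i-\dot z_j\rangle\le0$. For $p>1$ or $p<0$, and $z\in\mathbb R^{2d}$, set
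$$u_i=b_ie^{-\lambda|z-z_i|^2},\quad G=\Big(\sum_i u_i^p\Big)^{1/p},\quad P_i=\frac{u_i^p}{G^p},\quad \bar z=\sum_iP_iz_i .$$
Then $\sum_iP_i=1$, and
$$\partial_tG=2\lambda G\sum_iP_i\langle z-z_i,\dot z_i\rangle,\quad \nabla G=-2\lambda G\,(z-\bar z),\quad \nabla P_i=2\lambda pP_i\,(z_i-\bar z).$$
Consequently
$$\begin{aligned}\partial_tG+\operatorname{div}\Big(G\sum_iP_i\dot z_i\Big)&=2\lambda(p-1)G\sum_iP_i\langle z_i-\bar z,\dot z_i\rangle\\&=\lambda(p-1)G\sum_{i,j}P_iP_j\langle z_i-z_j,\dot z_i-\dot z_j\rangle .\end{aligned}$$
Since $G\le\sum_i u_i$, all terms have Gaussian decay, uniformly in $t$. Hence $\int G\,dz$ is nonincreasing in $t$ if $p>1$, and nondecreasing if $p<0$.

At each endpoint of the motion, the $d$ unused coordinates contribute the same factor $(\pi/\lambda)^{d/2}$. Cancel it and let $p\to\pm\infty$, using dominated convergence. ∎

**Proof of Theorem 1(c).** Let $\psi_x(z)=\max_i(|z-x_i|^2-r_i^2)$, and define $\psi_y$ likewise. By (3), for every $\lambda>0$,
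$$\operatorname{vol}\{\psi_x<0\}\le\int e^{-\lambda\psi_x}\le\int e^{-\lambda\psi_y}.\tag{5}$$
We may assume that the left side is positive. Then the middle term tends to infinity with $\lambda$, which forces $\min\psi_y<0$.

Let $A(s)=\operatorname{vol}\{\psi_y<s\}$. Since $\psi_y$ is convex, the Brunn–Minkowski inequality shows that $A^{1/d}$ is concave on $(\min\psi_y,\infty)$. It is also increasing and unbounded, so a supporting line at $0$ has positive slope. Thus there is $\lambda>0$ such that $A(s)\le A(0)(1+\lambda s/d)_+^d$ for all real $s$. For this $\lambda$,
$$\int e^{-\lambda\psi_y}=\int_{\mathbb R}\lambda e^{-\lambda s}A(s)\,ds\le A(0)\int_{-d}^\infty e^{-u}(1+u/d)^d\,du=M_dA(0).$$
Together with (5), this proves (c). ∎

## 3. Unions

### 3.1 Power cells

If $x_i=x_j$, then $y_i=y_j$ and we may delete the smaller ball from both families. So assume that the $x_i$ are distinct.

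Partition $\bigcup_iB(y_i,r_i)$ into measurable sets $A_i\subset B(y_i,r_i)$, and put $m_i=\operatorname{vol}A_i$. Delete the indices with $m_i=0$. This leaves $\sum_i m_i$ unchanged and increases neither $L$ nor
$$V=\operatorname{vol}\bigcup_iB(x_i,r_i).$$
For part (a) we must show that $\sum_im_i\le40dL^2V$.

For $c\in\mathbb R^N$ and $\rho>0$, define the power cells and their truncated volumes by
$$C_i(c)=\{z:\ |z-x_i|^2-c_i\le|z-x_j|^2-c_j\ \text{ for all }j\},$$
$$v_i(c,\rho)=\operatorname{vol}\big(C_i(c)\cap B(x_i,\rho r_i)\big).$$
The function $v_i(c,\cdot)$ is continuous and nondecreasing. Two different cells meet only within a hyperplane, so
$$\sum_iv_i(c,1)\le V\qquad\text{for every }c.\tag{6}$$

The inequalities defining $C_i(c)$ are affine in $(z,c)$. Hence, for $0<t<1$,
$$(1-t)C_i(c)+tC_i(c')\subset C_i((1-t)c+tc').$$
The Brunn–Minkowski inequality then gives
$$v_i\big((1-t)c+tc',\,(1-t)\rho+t\rho'\big)\ge v_i(c,\rho)^{1-t}\,v_i(c',\rho')^t.\tag{7}$$

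Since $x_i\in C_i(0)$, the same inclusion shows that, for $\rho\ge1$, the homothety with center $x_i$ and ratio $1/\rho$ maps $C_i(c)$ into $C_i(c/\rho)$. Thus $v_i(c,\rho)\le\rho^dv_i(c/\rho,1)$. By (6),
$$\sum_iv_i(c,\rho)\le\rho^dV\qquad(\rho\ge1).\tag{8}$$

### 3.2 A partition for each variance

Put $w_\kappa(\rho)=2\kappa\rho\,e^{\kappa(1-\rho^2)}$. The next lemma turns (2) into a separate inequality for each index. The variational argument is of the kind used to construct power diagrams with prescribed masses [5].

**Lemma 5.** *For every $\lambda>0$ there is $c\in\mathbb R^N$ such that*
$$\int_0^\infty v_i(c,\rho)\,w_{\lambda r_i^2}(\rho)\,d\rho\ge m_i\qquad\text{for all }i.$$

*Proof.* Let $\gamma_i(z)=e^{\lambda(r_i^2-|z-x_i|^2)}$, and let $F(b)=\int\max_ib_i\gamma_i$ for $b\in[0,\infty)^N$. We have $e^{\lambda(r_i^2-|z-y_i|^2)}\ge1$ on $A_i$, so (2) gives
$$F(b)\ge\sum_ib_im_i .$$
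Let $b$ minimize the continuous function $F$ on the compact simplex $\{b\ge0:\sum_i b_im_i=1\}$. Then $F(b)\ge1$. By homogeneity, for $\varepsilon>0$,
$$F(b+\varepsilon e_i)\ge(1+\varepsilon m_i)F(b)\ge F(b)+\varepsilon m_i .$$
On the other hand,
$$F(b+\varepsilon e_i)-F(b)\le\varepsilon\int_{\{(b_i+\varepsilon)\gamma_i\ge\max_jb_j\gamma_j\}}\gamma_i .$$
Dividing by $\varepsilon$ and letting $\varepsilon\downarrow0$, we obtain
$$\int_{\{b_i\gamma_i=\max_jb_j\gamma_j\}}\gamma_i\ge m_i>0.$$
In particular the domain of integration is nonempty, so $b_i>0$ for every $i$. With $c_i=r_i^2+\lambda^{-1}\log b_i$, that domain is $C_i(c)$. Finally,
$$\gamma_i(z)=\int_{|z-x_i|/r_i}^\infty w_{\lambda r_i^2}(\rho)\,d\rho,$$
and Fubini's theorem gives the claim. ∎

### 3.3 Interpolating two partitions

We need a one-dimensional inequality. Its proof uses the transport parametrization familiar from the Prékopa–Leindler inequality and from Ball [6], but the two variables move in opposite directions.

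**Lemma 6.** *Let $\phi,\chi:(0,\infty)\to[0,\infty)$ be integrable, with integrals at least $M>0$. Assume that each is positive and continuous on an open interval and vanishes outside it. Let $H:(0,1)\to[0,\infty)$ be measurable, and suppose that*
$$H(t)\ge\sqrt{ab}\;\phi(a)^{1-t}\chi(b)^t\qquad\text{whenever }a,b>0\text{ and }t=\frac a{a+b}.$$
*Then $\displaystyle\int_0^1\frac{H(t)\,dt}{\sqrt{t(1-t)}}\ge M$.*

*Proof.* For $0<u<M$, define $a(u)$ and $b(u)$ by
$$\int_0^{a(u)}\phi=u=\int_{b(u)}^\infty\chi .$$
These are positive $C^1$ functions, with $a'=1/\phi(a)$ and $b'=-1/\chi(b)$. For $t=a/(a+b)$, the weighted arithmetic–geometric mean inequality gives
$$t'=\frac{(1-t)a'+t|b'|}{a+b}\ge\frac1{(a+b)\,\phi(a)^{1-t}\chi(b)^t}>0.$$
Since $\sqrt{t(1-t)}=\sqrt{ab}/(a+b)$, it follows that $H(t)\,t'/\sqrt{t(1-t)}\ge1$. Integrate over $u\in(0,M)$ and change variables. ∎

**Lemma 7.** *Let $0<\kappa\le\kappa'\le\kappa+\sqrt\kappa$ and $M>0$. Suppose that*
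$$\int_1^\infty v_i(c,\rho)w_\kappa(\rho)\,d\rho\ge M\qquad\text{and}\qquad\int_0^1v_i(c',\rho)w_{\kappa'}(\rho)\,d\rho\ge M.$$
*Then*
$$M\le2(\sqrt\kappa+1)\int_0^1\frac{v_i((1-t)c+tc',1)}{\sqrt{t(1-t)}}\,dt .$$

*Proof.* Define
$$\phi(a)=v_i(c,1+a)\,w_\kappa(1+a),\qquad \chi(b)=v_i(c',1-b)\,w_{\kappa'}(1-b),$$
with $\chi(b)=0$ for $b\ge1$. These functions satisfy the assumptions of Lemma 6.

Let $a>0$, $0<b<1$ and $t=a/(a+b)$. Then $(1-t)(1+a)+t(1-b)=1$. By (7),
$$\phi(a)^{1-t}\chi(b)^t\le v_i((1-t)c+tc',1)\;w_\kappa(1+a)^{1-t}\,w_{\kappa'}(1-b)^t .$$
Also $(1+a)^{1-t}(1-b)^t\le1$. So the product of the last two factors is at most $2\kappa'e^{E}$, where
$$\begin{aligned}E&=-(1-t)\kappa(2a+a^2)+t\kappa'(2b-b^2)\\&=\frac{ab}{a+b}\big(2(\kappa'-\kappa)-\kappa a-\kappa'b\big)\\&\le(\kappa'-\kappa)\sqrt{ab}-\kappa ab .\end{aligned}$$
With $\sigma=\sqrt{\kappa ab}$, this gives $E\le\sigma-\sigma^2$. Since $\log\sigma\le\sigma-1\le\sigma^2-\sigma$, we have $\sigma e^{\sigma-\sigma^2}\le1$. Therefore
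$$\sqrt{ab}\cdot2\kappa'e^E\le\frac{2\kappa'}{\sqrt\kappa}\le2(\sqrt\kappa+1).$$
Apply Lemma 6 with $H(t)=2(\sqrt\kappa+1)\,v_i((1-t)c+tc',1)$. ∎

### 3.4 Proof of Theorem 1(a)

Rescale so that $1/L\le r_i\le1$, and put $D=dL^2$. Define
$$\lambda_0=1,\qquad\lambda_{j+1}=\min\{\lambda_j+\sqrt{\lambda_j},\,D\},$$
and stop at the first $J\ge0$ with $\lambda_J=D$. If $J\ge1$, then
$$\sum_{j<J}\sqrt{\lambda_j}=\lambda_{J-1}-1+\sqrt{\lambda_{J-1}}\le D+\sqrt D-1\le\tfrac54D.\tag{9}$$
If $J=0$, the sum is empty.

Let $c^j$ be given by Lemma 5 for $\lambda_j$. Say that $i$ is *outer at step $j$* if
$$\int_1^\infty v_i(c^j,\rho)\,w_{\lambda_jr_i^2}(\rho)\,d\rho\ge m_i/2 .$$
Otherwise say that $i$ is *inner at step $j$*. In that case the corresponding integral over $(0,1)$ is at least $m_i/2$. Every index belongs to at least one of the following three groups.

**Indices that are inner at step $0$.** For these,
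$$\frac{m_i}2\le v_i(c^0,1)\int_0^1w_{r_i^2}=(e^{r_i^2}-1)\,v_i(c^0,1)\le(e-1)\,v_i(c^0,1).$$
By (6), their masses $m_i$ sum to at most $2(e-1)V$.

**Indices that are outer at step $J$.** Here $d\le\lambda_Jr_i^2\le dL^2$, so $w_{\lambda_Jr_i^2}\le L^2w_d$ on $[1,\infty)$. Use (8), the bound $\rho^d\le e^{d(\rho^2-1)/2}$, and the substitution $u=d(\rho^2-1)$. The masses of these indices sum to at most
$$2L^2V\int_1^\infty\rho^dw_d(\rho)\,d\rho\le2L^2V\int_0^\infty e^{-u/2}\,du=4L^2V.$$

**Indices that are outer at some step $j<J$ and inner at step $j+1$.** Put $\kappa=\lambda_jr_i^2$ and $\kappa'=\lambda_{j+1}r_i^2$. Since $r_i\le1\le\lambda_j$,
$$0\le\kappa'-\kappa\le r_i^2\sqrt{\lambda_j}\le\sqrt\kappa,\qquad\sqrt\kappa+1\le2\sqrt{\lambda_j}.$$
Lemma 7 with $M=m_i/2$ gives
$$m_i\le8\sqrt{\lambda_j}\int_0^1\frac{v_i((1-t)c^j+tc^{j+1},1)}{\sqrt{t(1-t)}}\,dt .$$
For fixed $j$, the vector $(1-t)c^j+tc^{j+1}$ does not depend on $i$. By (6), the indices that cross at step $j$ therefore have total mass at most $8\pi\sqrt{\lambda_j}\,V$. By (9), the whole group has mass at most $10\pi DV$.

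Adding the three bounds,
$$\sum_im_i\le\big(2(e-1)+4L^2+10\pi dL^2\big)V\le40\,dL^2\,V.\qquad∎$$

### 3.5 Proof of Theorem 1(b)

Let $I_k=\{i:2^k\le r_i<2^{k+1}\}$ for $k\in\mathbb Z$. Put $n=\lceil\log_2d\rceil+2\le\log_2(8d)$ and $\rho=1+1/d$. If $i\in I_k$, $j\in I_l$ and $l\ge k+n$, then $2r_i\le r_j/d$.

Fix a residue class modulo $n$, and go through the sets $I_k$ in this class in decreasing order of $k$. Discard $i\in I_k$ if $B(x_i,r_i)$ meets a ball $B(x_j,r_j)$ retained from an earlier set. Let $I_k'$ be the set of retained indices in $I_k$. The sets
$$U_k=\bigcup_{j\in I_k'}B(x_j,r_j)$$
are then pairwise disjoint within the residue class.

If $i$ is discarded because of $j$, then $|y_i-y_j|\le|x_i-x_j|<r_i+r_j$. Hence
$$B(y_i,r_i)\subset B(y_j,r_j+2r_i)\subset B(y_j,\rho r_j).$$
So the balls $B(y_j,\rho r_j)$ with $j$ retained cover all the balls $B(y_i,r_i)$ of the residue class.

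The configuration $(y_j/\rho)$ is also a contraction of $(x_j)$. Part (a), with $L\le2$, gives
$$\operatorname{vol}\bigcup_{j\in I_k'}B(y_j,\rho r_j)=\rho^d\operatorname{vol}\bigcup_{j\in I_k'}B(y_j/\rho,r_j)\le160\,e\,d\operatorname{vol}U_k .$$
Summing over $k$, the residue class contributes at most $160\,e\,d\operatorname{vol}\bigcup_iB(x_i,r_i)$. There are $n$ classes, and $160e<440$. ∎

## 4. Proof of Theorem 2

Let $\mu$ be the law of $X$ and $g$ the density of $W$. For $u>0$, let $r(u)\in[0,\infty)$ be the radius of the ball $\{g>u\}$. Then $X+W$ and $T(X)+W$ have the densities
$$f(z)=\int\!\!\int_0^\infty\mathbf 1_{B(x,r(u))}(z)\,du\,d\mu(x),\qquad \tilde f(z)=\int\!\!\int_0^\infty\mathbf 1_{B(T(x),r(u))}(z)\,du\,d\mu(x).\tag{10}$$

### Part (a)

For $\tau>0$, let $\{(x_i,u_i)\}$ be a Poisson process on $\mathbb R^d\times(0,\infty)$ with intensity $\tau\,d\mu\,du$. By (10), a point $z$ lies in $\bigcup_iB(x_i,r(u_i))$ with probability $1-e^{-\tau f(z)}$. It lies in $\bigcup_iB(T(x_i),r(u_i))$ with probability $1-e^{-\tau\tilde f(z)}$.

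Theorem 1(b) extends to countable families by monotone convergence. Apply it to each realization and take expectations:
$$\int(1-e^{-\tau\tilde f})\le K_d\int(1-e^{-\tau f}).\tag{11}$$
Letting $\tau\to\infty$ gives the case $\alpha=0$. For $0<\alpha<1$, the identity
$$t^\alpha=\frac\alpha{\Gamma(1-\alpha)}\int_0^\infty(1-e^{-\tau t})\,\tau^{-1-\alpha}\,d\tau$$
and (11) give $\int\tilde f^\alpha\le K_d\int f^\alpha$, which is the claim.

If $W$ is uniform on a ball, all the nonempty balls are congruent, and Theorem 1(a) gives the constant $40d$. ∎

### Part (c)

Let $X_1,\dots,X_m$ be independent copies of $X$. By (10),
$$\int f^m=\mathbb E\int_{(0,\infty)^m}\operatorname{vol}\bigcap_{k=1}^mB(X_k,r(u_k))\,du .$$
The same formula holds for $\tilde f$, with centers $T(X_k)$. Theorem 1(c) gives $\int f^m\le M_d\int\tilde f^m$. ∎

### Part (b)

For $\alpha$ near $1$ we compare $W$ with a Gaussian. Let $\omega_d=\operatorname{vol}B(0,1)$, and let $W_0$ have the density
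$$k(z)=\frac{d^d}{d!\,\omega_d}\,e^{-d|z|}.$$
Call a random vector *normalized* if it has a radially symmetric density bounded by $M_dk$. In particular, $W_0$ is normalized.

*Every radially symmetric log-concave vector has a normalized dilate.* Write its density as $G(|z|)$, with $G$ nonincreasing, log-concave and upper semicontinuous. Dilate so that $r^dG(r)$ is maximal at $r=1$. The concave function $\log(G(r)/G(1))$ then lies below $-d\log r$ and agrees with it at $r=1$. Hence it lies below the tangent line $d(1-r)$. Since $\omega_dG(1)\le1$,
$$G(|z|)\le\omega_d^{-1}e^{d(1-|z|)}=M_dk(z).$$

**Lemma 8.** *Let $0<s\le\frac12$, $1-s\le\alpha\le1$ and $\eta=ds+s^{-1}\log(2M_d)$. If $W$ and $W'$ are normalized and independent of a random vector $Y$, then*
$$h_\alpha(Y+W)\le h_\alpha(Y+W')+2\eta+\log M_d .$$

*Proof.* Let $q$ be the density of $Y+W_0$, and put $\ell=-\log q$. Since $\log k$ is $d$-Lipschitz and bounded above, $\ell$ is $d$-Lipschitz and bounded below.

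For a real random variable $\xi$, put $\mathcal L_\varepsilon(\xi)=\varepsilon^{-1}\log\mathbb Ee^{\varepsilon\xi}$ and $\mathcal L_0(\xi)=\mathbb E\xi$. This quantity is nondecreasing in $\xi$ and in $\varepsilon$, and it is additive over independent sums. Take $\varepsilon=1-\alpha$. For $S$ independent of $Y$, define
$$\Lambda(S)=\mathcal L_\varepsilon(\ell(Y+S))\in(-\infty,\infty].$$

Write $W=R\Theta$, where $R=|W|$ and $\Theta$ is uniform on the unit sphere and independent of $R$. The variable $\Delta=d\,|R-1|$ is independent of $(Y,\Theta)$, and
$$|\ell(Y+W)-\ell(Y+\Theta)|\le\Delta .$$
The variable $\zeta=d\,|W_0|$ has the gamma distribution with shape $d$. Thus, for $|t|\le\frac12$,
$$\mathbb Ee^{t(\zeta-d)}=\big(e^{-t}/(1-t)\big)^d\le e^{dt^2}.$$
Since $W$ is normalized, $\mathbb Ee^{s\Delta}\le M_d\,\mathbb Ee^{s|\zeta-d|}\le2M_de^{ds^2}$. Therefore
$$\mathcal L_\varepsilon(\Delta)\le\mathcal L_s(\Delta)\le\eta,\qquad\mathcal L_\varepsilon(-\Delta)\ge\mathcal L_{-s}(-\Delta)\ge-\eta.$$
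It follows that
$$\Lambda(\Theta)-\eta\le\Lambda(W)\le\Lambda(\Theta)+\eta.\tag{12}$$
The same bounds hold for $W_0$ and $W'$.

Let $p$ be the density of $Y+W$. Since $p\le M_dq$,
$$h_\alpha(Y+W)=\mathcal L_\varepsilon(-\log p(Y+W))\ge\Lambda(W)-\log M_d .$$
In the other direction,
$$h_\alpha(Y+W)\le\alpha\Lambda(W)+(1-\alpha)\Lambda(W_0).$$
For $\alpha<1$ this is Hölder's inequality, $\int p^\alpha\le(\int pq^{\alpha-1})^\alpha(\int q^\alpha)^{1-\alpha}$. For $\alpha=1$ the last term is absent, and it is Gibbs' inequality.

Combining these bounds with (12),
$$\Lambda(\Theta)-\eta-\log M_d\le h_\alpha(Y+W)\le\Lambda(\Theta)+\eta .$$
The same holds for $W'$, which proves the lemma. ∎

We now use [2, Theorem 1.5]. It states that if $Z$ is an isotropic Gaussian, then
$$h_\alpha(T(X)+Z)\le h_\alpha(X+Z)\tag{13}$$
for $\alpha\ge1$, and also for $\alpha<1$ when $\mathbb E|X|<\infty$. For $0<\alpha<1$ the moment condition can be dropped. Apply (13) to $X$ conditioned on $|X|\le n$, cancel the normalizing constant, and let $n\to\infty$ by monotone convergence.

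Rescale $X$, $W$ and $T$ together so that $W$ is normalized, and choose a normalized isotropic Gaussian $Z$. Put $s=\frac12\sqrt{\log(2d)/d}\le\frac12$.

If $1-s\le\alpha\le1$, apply Lemma 8 with $Y=T(X)$, then (13), then Lemma 8 with $Y=X$. This gives
$$h_\alpha(T(X)+W)\le h_\alpha(X+W)+4\eta+2\log M_d .$$
If $0\le\alpha<1-s$, part (a) gives an error of at most $s^{-1}\log K_d$. Both errors are $O(\sqrt{d\log(2d)})$. ∎

## 5. Proof of Theorem 3

The argument is a smooth version of Csikós's variation formula [10] and of the lifting by two dimensions due to Bezdek and Connelly [7]; compare also [8].

**Step 1: motions.** In each case, any finite configuration $(x_i)$ can be moved to $(T(x_i))$, up to congruences, by a piecewise smooth motion in $\mathbb R^{d+2}$ along which no distance increases.

- If $d\le2$, use (4), since $2d\le d+2$.
- If $T$ is a strong contraction, that is, $|T_k(x)-T_k(x')|\le|x_k-x'_k|$ for every coordinate $k$, apply (4) to one coordinate at a time. This needs one extra dimension.
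- If $T$ is affine, the singular value decomposition makes it a strong contraction up to isometries.
- If $T$ is the 1-Lipschitz gradient of a convex function, use $(1-t)x_i+tT(x_i)$. Put $a=x_i-x_j$ and $b=T(x_i)-T(x_j)$. The convex function $|(1-t)a+tb|^2$ has derivative $2(|b|^2-\langle a,b\rangle)$ at $t=1$. This is nonpositive by the standard co-coercivity inequality for such gradients, so the function is nonincreasing on $[0,1]$.

**Step 2: the smooth case.** Let $\mu=\sum_ip_i\delta_{x_i}$ be finitely supported. Let $g(z)=\psi(|z|^2)$, where $\psi$ is smooth, nonincreasing and zero for large arguments. Let $\Phi$ be smooth and convex with $\Phi(0)=0$. Put
$$H(u_1,\dots,u_N)=\Phi\Big(\sum_ip_i\psi(u_i)\Big).$$
Subscripts on $H$ denote partial derivatives. For $i\ne j$ we have $H_{ij}=\Phi''\,p_ip_j\psi'(u_i)\psi'(u_j)\ge0$.

Let $z_i(t)$ be the motion from Step 1. Evaluate $H$ and its derivatives at $u_i=|z-z_i(t)|^2$, and define
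$$Q(t)=\int_{\mathbb R^{d+2}}\sum_jH_j\,dz .$$
All integrands have compact support. Differentiation and the divergence theorem give
$$Q'=-2\int\sum_{i,j}H_{ij}\langle z-z_i,\dot z_i\rangle,\qquad 0=\int\operatorname{div}\sum_iH_i\dot z_i=2\int\sum_{i,j}H_{ij}\langle z-z_j,\dot z_i\rangle .$$
Adding these identities and symmetrizing,
$$Q'=\int\sum_{i\ne j}H_{ij}\langle z_i-z_j,\dot z_i-\dot z_j\rangle\le0 .$$

The quantity $Q$ is invariant under congruences. When the centers are $(x_i,0)\in\mathbb R^d\times\mathbb R^2$, polar coordinates in $\mathbb R^2$ give
$$Q=\pi\int_{\mathbb R^d}\int_0^\infty\frac{d}{ds}H\big((|z-x_i|^2+s)_i\big)\,ds\,dz=-\pi\int_{\mathbb R^d}\Phi(f),$$
where $f=\sum_ip_i\,g(\cdot-x_i)$. At the other endpoint, $Q=-\pi\int\Phi(\tilde f)$ with $\tilde f=\sum_ip_i\,g(\cdot-T(x_i))$. Hence $\int\Phi(f)\le\int\Phi(\tilde f)$.

**Step 3: approximation.** Taking for $\Phi$ mollifications of $(t-\tau)_+$, we obtain
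$$\int(f-\tau)_+\le\int(\tilde f-\tau)_+\qquad\text{for all }\tau>0.\tag{14}$$
Both sides are continuous under $L^1$ convergence of $f$ and $\tilde f$. Every radially decreasing density is an $L^1$ limit of kernels as in Step 2. If finitely valued vectors $X_n$ converge to $X$ almost surely, then
$$\|f_{X_n+W}-f_{X+W}\|_1\le\mathbb E\,\|g(\cdot-X_n)-g(\cdot-X)\|_1\to0,$$
and likewise for $T(X_n)$. So (14) holds for all $X$ and all radially decreasing $W$.

For probability densities, (14) is a standard equivalent form of the majorization $f\preceq\tilde f$. It implies the Rényi entropy inequalities; see [1, Section 2]. ∎
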